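\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[a4paper, total={15cm, 24cm}]{geometry}

\newcommand{\mR}{\mathbb{R}}
\newcommand{\pp}{\mathbf{p}}
\newcommand{\qq}{\mathbf{q}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\xx}{\mathbf{x}}
\newcommand{\yy}{\mathbf{y}}
\newcommand{\GG}{\mathbf{G}}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\vp}{\varphi}
\newcommand{\p}{\partial}
\newcommand{\W}{\Omega}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Tc}{\mathcal{T}}
\newcommand{\Wc}{\mathcal{W}}
\newcommand{\ov}{\overline}
\newcommand{\ret}{\mathrm{ret}}
\newcommand{\adv}{\mathrm{adv}}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\no}[1]{\,{:}\,#1\,{:}\,}
\DeclareMathOperator{\supp}{supp}

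\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}

\title{Infrared factorization in quantum electrodynamics\\ to all orders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
The adiabatic limit of renormalized spinor electrodynamics is investigated between states of any number of electrons and positrons with distinct velocities. It is proved, in every order of perturbation theory, that the whole infrared divergence of the scattering amplitudes, and of the matrix elements of interacting fields, is contained in the exponential of an explicit classical expression. After its removal the limit exists as a distribution in the physical region, and does not depend on the switching function. If a smoothed radial gauge factor is attached to each particle, only one-particle phases have to be removed. The past and spacelike asymptotics of the current and of the electromagnetic field receive no corrections from higher orders, and the soft photon theorem and the matching property hold in all orders. The results concern matrix elements. Real photons of fixed nonzero energy are not admitted in the external states.
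\end{abstract}

\section{Introduction}

The perturbative construction of quantum electrodynamics (QED) consists of two steps of very different status.\\
1/ The charge $e$ is replaced by a test function $g(x)$, and the scattering operator $S(g)$ and the interacting fields are obtained as formal power series of operators in the Fock space. This step contains the ultraviolet problem, and it is settled by the method of Epstein and Glaser \cite{eg73,sch95,df99}.\\
2/ One puts $g(x)=e\chi(x/T)$, with $\chi=1$ near the origin, and lets $T$ tend to infinity. This step contains the infrared problem.

In massive theories the second step may be performed for the scattering operator \cite{eg76}. In QED it may be performed for vacuum expectation values \cite{bs75,duc18}, but between states of charged particles the limit does not exist. This is the perturbative side of the infraparticle problem \cite{bn37,buch86}. The accepted account of the divergence is that it exponentiates:
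\begin{equation}\label{int_fact}
 \br{p'|S(g)|p}\ \sim\ T^{\,\Gamma(p',p)}\times(\text{a finite amplitude})\,,
\end{equation}
where $\Gamma$ is exactly of second order in the physical charge, and depends only on the charges and velocities of the external particles. Inclusive cross sections rest on this formula, and so do the modified scattering operators in the manner of Dollard, Kulish and Faddeev \cite{dol64,kf70}.

Formula \eqref{int_fact} goes back to Yennie, Frautschi and Suura \cite{yfs61} and to Weinberg \cite{wei65}; see also \cite{gy73}, and \cite{sta00} for a treatment based on Wightman functions. The classical derivations identify the leading regions of Feynman integrals. They do not estimate the remainders, which in the physical region are distributions. Mathematical results have been confined to low orders. The most complete are due to Duch \cite{duc21}, who defined a modified scattering operator and modified interacting fields, and proved the existence of their adiabatic limits up to the second and the first order, respectively. He conjectured existence in all orders, and observed that this is formally equivalent to the factorization \eqref{int_fact}. The recent article \cite{fs26} also leaves the statement for all orders open.

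A related question was raised by Herdegen \cite{her23}. He uses an extended algebra of free fields \cite{her98} and the almost radial gauge \cite{her22}, in which the interaction along the asymptotic trajectories is suppressed. In the first order he finds that the electrons need no dressing, that the asymptotic current is that of free particles, and that the spacelike tail of the field is the sum of their Coulomb fields and of the tail of the incoming radiation. He conjectures that higher orders do not change this picture, and that the tail agrees with the one formed from outgoing quantities. Renormalization, which is needed beyond the first order, is not treated there.

In this article we prove the factorization \eqref{int_fact} in all orders, and we use it to establish, for matrix elements, the conjectured asymptotics of the current and the field. The plan is as follows. Section~\ref{main} describes the results and the method. Section~\ref{top} recalls the time-ordered products and defines their classical counterpart. The two are compared at large scales in Section~\ref{one} for one particle, and in Section~\ref{sev} for several. The main result, Theorem~\ref{ad_main}, is proved in Section~\ref{ad}. Its consequences are derived in Sections~\ref{exp} and~\ref{space}, and discussed in Section~\ref{diss}. The Appendix contains the calculation of $\Gamma$.

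\section{Main ideas}\label{main}

We allow the coupling $g$, an external potential $a$ and an external current $J$ to vary on all scales, with the decay dictated by their dimensions. For such data $G$, let $e^{\Wc(G)}$ be the amplitude in the model in which the external particles are replaced by classical charges moving along rays from the origin. We shall prove the following.
\begin{itemize}
\item[(i)] The quotient of the true amplitude by $e^{\Wc(G)}$ changes by $O(R^{-\beta})$, for any $\beta<\frac12$, when $G$ is changed outside the ball of radius $R$ (Theorem~\ref{ad_main}). The same holds for matrix elements of products of interacting fields. This gives \eqref{int_fact} (Theorem~\ref{exp_yfs}).
\item[(ii)] With a smoothed radial gauge factor attached to each particle, $e^{\Wc}$ reduces to a product of one-particle phases (Theorem~\ref{exp_undress}).
\item[(iii)] The asymptotic current and field are those of the classical model (Theorem~\ref{space_lim}), and the soft photon theorem and the matching property hold (Theorem~\ref{space_soft}).
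\end{itemize}

No individual Feynman graph is analysed. The proof has three elements.

First, consider at most one fermion, and test functions dilated by a large factor $s$. The time-ordered products then agree with the classical ones up to $O(s^{-1+\epsilon})$. Off the diagonal this follows from lower orders by causality. On the diagonal finitely many local terms may obstruct it, and these are removed by the Ward identities and the on-shell normalization. For vacuum expectation values an infrared induction of this kind is due to Blanchard and S\'en\'eor and to Duch \cite{bs75,duc18}. Here it is carried out along the world line of a massive particle.

Second, doubling the size of the interaction region multiplies $S(G)$ from both sides by operators localized far from the origin. This is the mechanism of the algebraic adiabatic limit \cite{bf00}. Far from the origin particles with distinct velocities are far apart, so the one-particle result applies to each of them separately. The terms which do not fit this description are $O(s^{-N})$ for all $N$, and for them temperedness is a sufficient bound.

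Third, in a given order only boundedly many of the $\log T$ doublings contribute nontrivially to any one term. This bounds the amplitudes by powers of $\log T$, which is enough to sum the errors.

We end this section with conventions. The Minkowski space $M$ has signature $(+,-,-,-)$, $V_\pm$ are the open light cones, and $|x|$ is the Euclidean norm in a fixed frame. We write $\br{x}=(1+|x|^2)^{1/2}$, also for lists of momenta. The electron mass is $1$, and $p=(p^0,\pp)$ is always on the mass shell. We use Heaviside units. Further,
\[
 D_+(x)=\int e^{-ik\cdot x}dm(k)\,,\quad dm(k)=\frac{d^3\kk}{2(2\pi)^3|\kk|}\,,\quad
 D_F(x)=\frac{-1}{4\pi^2(x^2-i0)}\,,
\]
so that $\Box D_F=-i\delta$, $D_F(x)-D_+(-x)=-iD^\ret(x)$, and $D_+(x)-D_+(-x)=-iD(x)$ with $D=D^\ret-D^\adv$. For vector fields we put
\[
 J(a)=\int J\cdot a\,dx\,,\qquad (J,J')_\#=\int J(x)\cdot J'(y)\,D_\#(x-y)\,dx\,dy\,,\quad \#=+,F\,,
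\]
and $W(J)=\frac12(J,J)_F$. Every statement on a formal series is a statement on each of its coefficients, with constants depending on the order. In estimates $N$ is arbitrary, and $N'$ is a sufficiently large number depending on the other parameters.

\section{Time-ordered products}\label{top}

\subsection{Quantum model}

The fields act in $\Fc=\Fc_D\otimes\Fc_A$, the Fock space of the Dirac field and of the potential in the Feynman gauge, $\br{\W,A_\mu(x)A_\rho(y)\W}=-\eta_{\mu\rho}D_+(x-y)$. The product $\br{\cdot,\cdot}$ and the adjoint are the covariant ones, and $\|\cdot\|$ is the usual auxiliary Hilbert norm. We write $A=A^++A^-$, where $A^-(x)=\int e^{-ik\cdot x}c(k)\,dm(k)$ is the annihilation part. The fermion annihilators $b(\pp)$ are normalized to $\delta(\pp-\pp')$. They carry suppressed indices of spin and of charge $\sigma=\pm1$. We put $j^\mu=\no{\bar\psi\ga^\mu\psi}$ and $\Lc=j\cdot A$.

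By a \emph{Wick distribution} $X(x_1,\dots,x_n)$ we mean a finite sum of translation-invariant tempered distributions multiplied by normal products of free fields. Products of Wick distributions in independent variables are again of this type \cite{eg73}. Expand $X(\vp)$ in normally ordered monomials of creation and annihilation operators. The kernel of a monomial is the value of a tempered distribution on $\vp$ times plane waves and spinors. Hence it is polynomially bounded, together with its derivatives in the fermion momenta. Let $\Pi$ be the created minus the annihilated four-momentum. By translation invariance,
\begin{equation}\label{top_transl}
 \text{the substitution}\quad \vp\to\sum_i\frac{\p\vp}{\p x_i^\mu}\quad\text{multiplies the kernel by}\ -i\Pi_\mu\,.
\end{equation}
Thus one gains any power of $\br{\Pi}^{-1}$. The created energy is the annihilated energy plus $\Pi^0$. Therefore the kernel, multiplied by any power of the former and divided by a suitable power of the latter, is square integrable. With $P^0$ the energy operator, it follows that
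\begin{equation}\label{top_temp}
 \|\br{P^0}^NX(\vp)\Psi\|\leq C\,\|\vp\|_{\mathcal S}\,\|\br{P^0}^{N'}\Psi\|
\end{equation}
for some Schwartz norm, and the same holds for each monomial. Here and below vectors have a bounded number of particles, on which the constants may depend.

The time-ordered products $\Tc(O_1(x_1),\dots,O_n(x_n))$ of $\Lc$ and its sub-polynomials are Wick distributions. They satisfy $\Tc(O)=O$, graded symmetry, causal factorization, the Wick expansion, the bound on the scaling degree, unitarity, the field equations and the Ward identities. They are covariant under the proper orthochronous Poincar\'e group, space inversion and charge conjugation. These conditions are listed in \cite[Section 2.2]{duc21}. The only result which we take from renormalization theory is the following (\cite{eg73,sch95}, and \cite[Appendix B]{df99} for the Ward identities).

\medskip\noindent
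\emph{If the products with fewer than $n$ arguments satisfy these conditions, then there exist products with $n$ arguments which satisfy them. For $n\geq2$ one may still add, subject only to the reality condition imposed by unitarity:
\begin{itemize}
\item[(a)] to $\Tc(\Lc,\dots,\Lc)$, a symmetric invariant numerical distribution supported on the diagonal, with at most four derivatives;
\item[(b)] to $\Tc(\Lc,\dots,\Lc)$, a multiple of $\delta(x_2-x_1)\cdots\delta(x_n-x_1)\no{\bar\psi\psi}(x_1)$;
\item[(c)] to $\Tc(j,j,\Lc,\dots,\Lc)$, a multiple of the numerical distribution given by the form $\int g^{n-2}\,\p_{[\mu}a_{\rho]}\p^{[\mu}a^{\rho]}dx$, together with the terms in $A$ which the Wick expansion then requires in $\Tc(j,\Lc,\dots,\Lc)$ and $\Tc(\Lc,\dots,\Lc)$.
\end{itemize}}
\noindent
These are the finite renormalizations of the vacuum phase, the mass and the charge. They will be fixed in Theorem~\ref{one_eik}.

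Let $G=(g,a,J,h)$ consist of complex test functions, where $h$ stands for Grassmann-valued spinor sources. The generating functional is the formal series in $G$
\[
 S(G)=\Tc\exp\Big(-i\int\big[g\Lc+a\cdot j+J\cdot A+\bar h\psi+\bar\psi h\big]dx\Big)\,.
\]
The charge is included in $g$, and `order' means the degree in $G$. Interacting fields are the derivatives of $iS(G)^{-1}S(G+G')$ with respect to $G'$. Denote by $X[\al]$ the result of the substitution $A\to A+\al$ in $X$, where $\al$ is a smooth solution of the wave equation. The conditions listed above give
\begin{gather}
 S(G_1+G_2+G_3)=S(G_1+G_2)\,S(G_2)^{-1}S(G_2+G_3)\label{top_caus}\\
 \hspace{10em}\text{if}\quad \supp G_1\cap(\supp G_3+\ov{V_-})=\emptyset\,,\nonumber\\
 S(G)^*=S(\bar G)^{-1}\,,\label{top_unit}\\
 S(G)[\al]=e^{-iJ(\al)}S(g,a+g\al,J,h)\,,\label{top_shift}\\
 S(g,a,J,0)=e^{W(J)}e^{-iA^+(J)}\,S(g,a+ig\,D_F*J,0,0)\,e^{-iA^-(J)}\,,\label{top_J}\\
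 S(g,a+\p\la,J,0)=S(g,a,J,0)\,,\qquad\la\in C_c^\infty(M)\,.\label{top_ward}
\end{gather}

\subsection{Classical model}

Let $I$ be a finite sum of real currents $p\int w(\tau)\delta(x-y-\tau p)\,d\tau$ on timelike lines, with smooth weights $w$. For compactly supported $G$ we define
\begin{equation}\label{top_E}
 E_I(G)=\exp\big[W(gI+J)-iI(a)\big]\no{e^{-iA(gI+J)}}\,.
\end{equation}
On a single line $D_F$ equals $-[4\pi^2(\tau-\tau')^2]^{-1}$ for $\tau\neq\tau'$. We extend it by taking the mean of $(\tau-\tau'\pm i0)^{-2}$. Different lines will always pass through the origin, with $gI$ vanishing near that point. The distribution $D_F(\tau p-\tau'p')$, for $(\tau,\tau')\neq0$, depends smoothly on $p\neq p'$, because the quadratic form $(\tau p-\tau'p')^2$ is nondegenerate. For $\tau\tau'<0$ it is smooth for all $p,p'$. The Fourier transform of $gI+J$ decreases rapidly on the light cone. Hence \eqref{top_E} is well defined, and smooth in the momenta.

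From
\[
 \no{e^{-iA(\ell)}}\no{e^{-iA(\ell')}}=e^{(\ell,\ell')_+}\no{e^{-iA(\ell+\ell')}}
\]
one finds that $E_I$ satisfies \eqref{top_caus}--\eqref{top_J}. For \eqref{top_caus} one uses $D_F=D_+$ outside $\ov{V_-}$. For \eqref{top_unit} one uses $2\,\mathrm{Re}\,W(\ell)=(\ell,\ell)_+$ for real $\ell$, which our extension respects. If the weights are constant, then \eqref{top_ward} holds as well.

The model is scale invariant. Namely, put
\begin{equation}\label{top_scale}
 G^s(x)=\big(g(x/s),\,s^{-1}a(x/s),\,s^{-3}J(x/s),\,0\big)\,,\qquad c_s(k)=s^{-1}c(k/s)\,.
\end{equation}
The operators $c_s$ satisfy the same commutation relations as $c$. Replacing $G$ by $G^s$, and dilating the lines with their weights, amounts to replacing $c$ by $c_s$ in \eqref{top_E}.

\section{One particle at large scales}\label{one}

Let $X$ be a time-ordered product of $n\geq1$ factors $\Lc$ or $j$, or a product of such distributions and their adjoints. Let $r$ be the number of factors $j$, and put $X_s(\vp)=s^{-r}X(\vp(\cdot/s))$ for $s\geq1$ and $\vp\in C_c^\infty(M^n)$. We write the monomials of $X_s(\vp)$ with no fermion operators, and those with one creator and one annihilator, as
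\begin{gather*}
 \int\nu_s(k',k)\,c_s^*(k')c_s(k)\,dm(k')\,dm(k)\,,\\
 \int b^*(\pp+\qq/s)\,\kappa_s(\pp,\qq;k',k)\,b(\pp)\,c_s^*(k')c_s(k)\,d^3\pp\,d^3\qq\,dm(k')\,dm(k)\,.
\end{gather*}
Here $k'$ and $k$ are lists of photon momenta, possibly empty, and $\kappa_s$ is a matrix, diagonal in the charge.

Let $\hat X^{\yy,\pp}(\vp)$ be formed in the same way as $X(\vp)$, but from the coefficients of $E_I$, where $I$ is the full line through $(0,\yy)$ with momentum $p$ and weight $\sigma$. It is smooth in $\yy,\pp$ and has compact support in $\yy$. We denote by $\hat\kappa(\pp,\qq;k',k)$ the kernels of the operator
\begin{equation}\label{one_hat}
 (2\pi)^{-3}\int e^{-i\qq\cdot\yy}\hat X^{\yy,\pp}(\vp)\,d^3\yy\,.
\end{equation}
They are polynomially bounded, with all derivatives in $\pp,\qq$. We call $X$ \emph{eikonal} if for each $\beta<1$, each multi-index $\ga$, and $\vp$ supported in any fixed compact set, all these kernels satisfy
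\begin{equation}\label{one_def}
 |\nu_s|+|\p^\ga_{\pp,\qq}(\kappa_s-\hat\kappa)|\leq Cs^{-\beta}\|\vp\|_{C^{N'}}\br{\pp,\qq,k',k}^{N'}\,.
\end{equation}
For $\pp'=\pp+\qq/s$ we shall use the four-vectors
\[
 Q=s(p'-p)\,,\qquad \hat Q=(\pp\cdot\qq/p^0,\qq)\,.
\]
One has $p\cdot Q\geq0$ and $p\cdot\hat Q=0$. Moreover $Q-\hat Q=O(1/s)$, with derivatives and up to polynomial factors.

\begin{lem}\label{one_kin}
(i) If $X$ is eikonal, then \eqref{one_def} holds with the last factor replaced by $\br{\pp,k}^{N'}\br{\qq,k'}^{-N}$. The kernels $\hat\kappa$ satisfy the same bound without the factor $s^{-\beta}$.\\
(ii) Consider a monomial of $X_s(\vp)$ which annihilates at most one fermion, of momentum $\pp$, and creates a larger number of them, of momenta $\pp'$. Its kernel, and each of its derivatives in $\pp,\pp'$, is bounded by $Cs^{-N}\|\vp\|_{C^{N'}}\br{\pp,k}^{N'}\br{\pp',k'}^{-N}$.
\end{lem}
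\begin{proof}
(i) For $\kappa_s$ we have $s\Pi=Q+\sum k'-\sum k$. Multiply this by $p$, and use $p\cdot Q\geq0$ and $p\cdot k'\geq|\kk'|/2p^0$. This bounds $k'$, and then also $\qq$:
\[
 \br{\qq,k'}\leq C\br{\pp}^2\br{k}\br{s\Pi}\,.
\]
By \eqref{one_def} the kernel $\kappa_s$ is polynomially bounded uniformly in $s$. By \eqref{top_transl} one gains any power of $\br{s\Pi}^{-1}$ at the cost of derivatives of $\vp$. A derivative of $Q$ costs at most a fixed polynomial factor. Hence $\p^\ga\kappa_s$ is bounded by $C\br{\pp,k}^{N'}\br{\qq,k'}^{-N}$. The same argument applies to $\hat\kappa$, with $\hat Q$ in place of $Q$, and to $\nu_s$, with $Q=0$. The geometric mean of these bounds and \eqref{one_def}, with weight close to $1$ on the latter, gives the claim.

(ii) If a fermion is annihilated, then by charge conservation at least three are created. Since $p\cdot p_i'\geq\max(1,p_i'^0/2p^0)$, we have $p\cdot(\sum p_i'-p)\geq\sum p_i'^0/3p^0$. Therefore
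\[
 s\sum p_i'^0+\sum|\kk'|\leq C\br{\pp}^2\br{k}\br{s\Pi}\,.
\]
If none is annihilated, this follows from the time component of $\Pi$. The kernel is polynomially bounded in $s$ and the momenta, and \eqref{top_transl} gives the claim.
\end{proof}

\begin{lem}\label{one_prod}
Products and adjoints of eikonal distributions are eikonal.
\end{lem}
\begin{proof}
The kernel of the adjoint is the conjugate of $\kappa_s(\pp+\qq/s,-\qq)$, and the shift of $\pp$ changes $\hat\kappa$ by $O(1/s)$. For a product $XY$ we expand the test function in a Fourier series, so that it suffices to consider tensor products. We apply Wick's theorem. In a term contributing to $\nu_s$ or $\kappa_s$ the monomial taken from $Y$ annihilates at most one fermion. If it creates more fermions than it annihilates, then the term is $O(s^{-N})$ by Lemma~\ref{one_kin}(ii), as the kernels of $X_s$ are polynomially bounded in $s$ and the momenta. The other terms are $\nu^X_s\nu^Y_s$, $\nu^X_s\kappa^Y_s$, $\kappa^X_s\nu^Y_s$ and
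\[
 \int\kappa^X_s(\pp+\qq'/s,\qq-\qq')\,\kappa^Y_s(\pp,\qq')\,d^3\qq'\,,
\]
integrated over the contracted photon momenta. The kernels of $Y$ decrease rapidly in all the integration variables, by Lemma~\ref{one_kin}(i). So the first three terms are $O(s^{-\beta})$. Up to $O(s^{-\beta})$, the last is the convolution of $\hat\kappa^X$ and $\hat\kappa^Y$ in $\qq$ at fixed $\pp$. By \eqref{one_hat} and Wick's theorem these convolutions sum to the kernels of $\hat X\hat Y$.
\end{proof}

\begin{thm}\label{one_eik}
The terms (a), (b), (c) may be chosen, in each order, so that all time-ordered products of $\Lc$ and $j$ are eikonal.
\end{thm}
\begin{proof}
In this proof the symbol $O(\cdot)$ includes the derivatives and the polynomial factors which appear in \eqref{one_def}. For $n=1$ we have $\nu_s=0$. The kernel of $b^*(\pp')b(\pp)$ in $j(x)$ is $e^{i(p'-p)\cdot x}$ times a smooth matrix, equal to $(2\pi)^{-3}\sigma p/p^0$ for $\pp'=\pp$. This gives the claim for $j$ and $\Lc$. Let $n\geq2$, assume the claim for fewer arguments, and choose any admissible products with $n$ arguments.

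\emph{Step 1. Reductions.} By the Wick expansion, a kernel with photon momenta is a sum of kernels without them. In the latter some factors $\Lc(x_i)$ are replaced by $j(x_i)$, and $\vp$ is multiplied by plane waves $e^{\mp ik\cdot x_i}$. The factor $1/s$ in $A^-(sx)=s^{-1}\int e^{-ik\cdot x}c_s(k)\,dm(k)$ accounts for the change of $r$. The same is true in the classical model. It is thus enough to consider the kernels without photons, for all $r$.

Each point outside the diagonal $x_1=\dots=x_n$ has a neighborhood in which the quantum and the classical product factorize causally, in the same way. By a partition of unity and Lemma~\ref{one_prod}, the estimate \eqref{one_def} holds for $\vp$ supported in any compact set disjoint from the diagonal.

\emph{Step 2. The obstruction is local.} We use the variables $x_1$ and $z=(x_i-x_1)_{i\geq2}$. The kernel of $b^*(\pp')b(\pp)$ in $\Tc$ has the form $e^{i(p'-p)\cdot x_1}t(z;\pp,\pp'-\pp)$. In the classical model
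\[
 \hat\kappa=\int e^{i\hat Q\cdot x_1}\,\hat t(\vp(x_1,\cdot);\pp)\,dx_1\,,\qquad \hat t(f(\cdot/s))=s^{r-1}\,\hat t(f)\,.
\]
Indeed, $\hat t$ consists of $n-1$ line integrals and $(n-r)/2$ propagators, or else it vanishes. We treat two cases together. In the first $\Delta_s=\kappa_s-\hat\kappa$, $u=t-\hat t$ and $d=1$. In the second $\Delta_s=\nu_s$, $u$ is the vacuum expectation value, $d=4$, and $Q=0$. In both
\begin{equation}\label{one_Delta}
 \Delta_s(\vp)=s^{d-r}\int e^{iQ\cdot x_1}\,u\big(\vp(x_1,\cdot/s);\pp,\qq/s\big)\,dx_1+O(1/s)\,.
\end{equation}
Take $\vp=\omega(x_1)e^{-iQ\cdot x_1}f(z)$, where $\int\omega=1$ and $f$ is supported in $\frac12\leq|z|\leq2$. Then Step~1 gives
\begin{equation}\label{one_ann}
 u\big(f(\cdot/\la);\pp,\qq/\la\big)=O(\la^{r-d-\beta})\,,\qquad\la\geq1\,.
\end{equation}

Now let $\vp$ be arbitrary. Choose a partition of unity $1=\sum\zeta_\la(z)$, $\la=1,2,4,\dots$, with $\zeta_\la(z)=\zeta(z/\la)$ for $\la\geq2$ and $\zeta$ supported in the above annulus. Put
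\[
 F_\la(\xi)=u\big(\zeta_\la\,\vp(x_1,\xi\,\cdot/\la);\pp,\xi\qq/\la\big)\,.
\]
The value of $u$ in \eqref{one_Delta} is $\sum_{\la\leq Cs}F_\la(\la/s)$. For bounded $\xi$ all derivatives of $F_\la$ are $O(\la^{r-d-\beta})$. This follows from \eqref{one_ann}, and for $\la=1$ from temperedness. We expand $F_\la$ at $0$, with a remainder of order $m_0=\max(0,d+1-r)$. The remainders contribute
\[
 s^{d-r}\sum_{\la\leq Cs}(\la/s)^{m_0}\,O(\la^{r-d-\beta})=O(s^{-\beta})\,,
\]
because $m_0+r-d-\beta>0$. For $m<m_0$ we have $m+r-d\leq0$. Hence the series $\sum_\la\la^mF_\la^{(m)}(0)$ converges, and its part with $\la>Cs$, multiplied by $s^{d-r-m}$, is $O(s^{-\beta})$. Thus
\begin{equation}\label{one_loc}
 \Delta_s(\vp)=\sum_{m=0}^{d-r}s^{d-r-m}\int e^{iQ\cdot x_1}\big(P_m(\qq,\p_z)\vp\big)(x_1,0)\,dx_1+O(s^{-\beta})\,.
\end{equation}
Here $P_m$ is a homogeneous polynomial of degree $m$. Its coefficients are smooth functions of $\pp$ with polynomially bounded derivatives. For $r>d$ the sum is empty, and there is nothing more to prove.

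\emph{Step 3. Vacuum terms.} Let $d=4$. The distributions on the diagonal in \eqref{one_loc} are the coefficients of an asymptotic expansion. So they inherit the permutation symmetry, the covariance, and the transversality at each vertex $j$ which is expressed by \eqref{top_ward}. For $r=0$ they are removed by a term (a). For $r=1,3$ they vanish by charge conjugation. For $r=4$ the Fourier transform is a constant transversal tensor, hence zero.

For $r=2$ it is a covariant transversal polynomial $P^{\mu\rho}$ of degree at most two. If $n=2$, then it is a multiple of $k^2\eta^{\mu\rho}-k^\mu k^\rho$. If $n>2$, then the momenta $k_1,k_2$ at the vertices $j$ are among the independent variables. Differentiating $k_{1\mu}P^{\mu\rho}=0$ one finds that $P$ vanishes at $k_1=0$, and similarly at $k_2=0$. So $P$ is bilinear in $k_1,k_2$, and it is then a multiple of $k_1\cdot k_2\,\eta^{\mu\rho}-k_2^\mu k_1^\rho$. In both cases it is removed by a term (c). These changes affect no other kernel without photons.

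\emph{Step 4. One-particle terms.} Let $d=1$ and $r=1$, with $j$ at the point $x_1$. The sum in \eqref{one_loc} is $\int e^{iQ\cdot x}C^\mu(\pp)\vp_\mu(x,\dots,x)\,dx$. Both models satisfy \eqref{top_ward}, so $\Delta_s$ vanishes for $\vp_\mu=\p\phi/\p x_1^\mu$. As $n\geq2$, the restriction of such $\vp_\mu$ to the diagonal is arbitrary. Hence $C^\mu=0$.

For $r=0$ we may take $\vp$ symmetric. Its first derivatives on the diagonal are then multiples of the derivatives of $\vp(x,\dots,x)$. Integration by parts gives
\begin{equation}\label{one_mass}
 \Delta_s(\vp)=\big(s\,C_0(\pp)+\qq\cdot\mathbf C_1(\pp)\big)\int e^{iQ\cdot x}\vp(x,\dots,x)\,dx+O(s^{-\beta})\,.
\end{equation}
By rotation invariance $C_0(0)$ is a scalar, and by charge conjugation it is the same for both charges. A term (b) shifts this scalar by an arbitrary number. We choose it so that $C_0(0)=0$. This leaves $\nu_s$ unchanged, and \eqref{one_mass} holds again for the new product. Space inversion reverses $\qq$ and acts trivially on the spin, so $\mathbf C_1(0)=0$. Thus at $\pp=0$ we have $\kappa_s\to\hat\kappa$, locally uniformly in $\qq$.

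Let $\Lambda$ be the boost from rest to $p$. By covariance $\kappa_s(\vp;\pp,\qq)$ is $\kappa_s(\vp\circ\Lambda;0,\qq_s)$ multiplied by normalization factors and Wigner rotations, where $\qq_s$ is the spatial part of $\Lambda^{-1}Q$. The product of these factors tends to $1/p^0$, and $\qq_s\to\qq_\infty$, the spatial part of $\Lambda^{-1}\hat Q$. On the other hand, a change of variables in \eqref{one_hat} gives $\hat\kappa(\vp;\pp,\qq)=\hat\kappa(\vp\circ\Lambda;0,\qq_\infty)/p^0$. Hence $\Delta_s\to0$ for every $\pp$. This forces $C_0=0$ and $\mathbf C_1=0$, and \eqref{one_def} follows.

\emph{Step 5. Unitarity.} Let $Z$ be the sum of the terms added to the $n$-th order part $S_n$ of $S$. The original products were unitary, so for the new ones
\[
 \sum_{m=0}^nS_m(\bar G)^*S_{n-m}(G)=Z(\bar G)^*+Z(G)\,.
\]
By Lemma~\ref{one_prod} and the unitarity of $E_I$, the kernels $\nu_s$, $\kappa_s$ of the left side tend to zero. The right side is a combination of terms (a), (b), (c), whose kernels tend to zero only if it vanishes. So the reality condition is satisfied, and the induction continues.
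\end{proof}

The last argument also shows that the choice is unique. It is the usual on-shell normalization: an electron acquires no phase proportional to the duration of the interaction, and the vacuum does not screen slowly varying external fields. We adopt it from now on.

\section{Several particles far from the origin}\label{sev}

From now on $p=(p_1,\dots,p_n)$ denotes a configuration of any fixed number of fermions, together with their charges and spins. Let $U$ be the open set of configurations with pairwise distinct momenta. For a compact, permutation-invariant $K\subset U$, let $\Dc(K)$ consist of the vectors with finitely many photons whose $\Fc_A$-valued wave functions are supported in $K$ and have finite norms
\[
 \|\Xi\|_{N,s}=\sum_{|\ga|\leq N}\|\br{sP^0_A}^N\p_p^\ga\,\Xi\|\,,
\]
where $P^0_A$ is the photon energy. Note that these norms increase with $s$.

Let $V$ be a coefficient of a fixed finite product of factors $S(G_i^s)^{\pm1}$, where $G_i^s$ is defined by \eqref{top_scale}. Let $\hat V$ be obtained by replacing $S$ with $E_I$, where $I$ is the sum of the full lines $\mR p_i$ with weights $\sigma_i$. It acts on $\Dc(K)$ pointwise in $p$. By \eqref{top_unit}, the pair $V^*,\hat V^*$ is of the same form.

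\begin{thm}\label{sev_thm}
Let the $G_i$ range over a bounded set of test functions supported in a compact set $\Oc\subset M\setminus\{0\}$. Let $K'\subset U$ be a compact neighborhood of $K$, and let $\beta<1$. For $\Xi\in\Dc(K)$ and $s\geq1$ one has $V\Xi=\Xi'+\Xi''$, where $\Xi'\in\Dc(K')$ and
\begin{equation}\label{sev_est}
 \|\hat V\Xi\|_{N,s}+s^\beta\|\Xi'-\hat V\Xi\|_{N,s}+s^N\|\br{P^0}^N\Xi''\|\leq C\|\Xi\|_{N',s}\,.
\end{equation}
\end{thm}
\begin{proof}
The bound on $\hat V\Xi$ follows from scale invariance and smoothness in $p\in U$. The asserted property is stable under products. To see this, apply it twice, with an intermediate compact set, and estimate the action of the second factor on $\Xi''$ by \eqref{top_temp}, which costs a fixed power of $s$. The coefficients of $S^{-1}$ are sums of products of those of $S$. So it suffices to consider a single factor $S(G^s)$. By \eqref{top_J}, which holds in both models, we may assume that $J=0$.

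Choose $\epsilon>0$ so that for $p\in K$ no ball of radius $2\epsilon$ centered in $\Oc$ meets two of the lines $\mR p_i$. We reduce to $G$ supported in a ball $\Oc_0$ of radius $\epsilon$ centered in $\Oc$. Write $G=G_1+\dots+G_l$ by means of a fine partition of unity in $x^0$, ordered in time, in which only neighbors overlap. Repeated use of \eqref{top_caus} gives
\[
 S(G)=S(G_l+G_{l-1})\,S(G_{l-1})^{-1}\cdots S(G_3+G_2)\,S(G_2)^{-1}S(G_2+G_1)\,.
\]
Each argument is now supported in a thin time slab. For such arguments the same formula applies to a partition in $x^1$, if non-neighbors are further apart than the thickness of the slab. We then do the same in $x^2$ and $x^3$. The identities hold also for $G^s$ and for $E_I$, so the reduction is achieved.

We are left with $V=X_s(\vp)$, where $X$ is a time-ordered product of $\Lc$ and $j$, and all arguments of $\vp$ are confined to $\Oc_0$. We go through its monomials.

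Suppose first that at least two fermions are annihilated, at points $sx_1$ and $sx_2$ with $x_1,x_2\in\Oc_0$. This involves the integral of $\Xi$ over two momenta $\pp_i,\pp_j$, with smooth spinors and the factor $\exp[-is(p_i\cdot x_1+p_j\cdot x_2)]$. One of the two lines stays at a distance at least $\epsilon$ from $\Oc_0$, so
\[
 |\xx_1-x_1^0\pp_i/p_i^0|+|\xx_2-x_2^0\pp_j/p_j^0|\geq\epsilon\,.
\]
Thus the phase is nonstationary. After integration by parts, the resulting vector and all its derivatives in $x_1,x_2$ are $O(s^{-N})\|\Xi\|_{N',s}$ in each energy norm. Expand its product with $\vp$ in a Fourier series, and apply \eqref{top_temp} to the rest of the monomial. This shows that the term may be included in $\Xi''$.

The monomials of Lemma~\ref{one_kin}(ii) go into $\Xi''$ as well. By Lemma~\ref{one_kin}(i), the kernels $\nu_s$ and $\p^\ga(\kappa_s-\hat\kappa)$ are square integrable in the photon momenta with the appropriate weights. As operators in $\Fc_A$, from the norm $\|\br{sP_A^0}^{N'}\cdot\|$ to the norm $\|\br{sP_A^0}^{N}\cdot\|$, they are therefore bounded by $Cs^{-\beta}$ and $Cs^{-\beta}\br{\qq}^{-N}$, respectively, for bounded $\pp$. The terms $\nu_s$ are put into $\Xi'$. The remaining terms give
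\[
 \sum_i\int\kappa_s(\pp_i-\qq/s,\qq)\,\Xi(\dots,\pp_i-\qq/s,\dots)\,d^3\qq\,.
\]
Let $\epsilon'$ be smaller than the distance from $K$ to the complement of $K'$. The region $|\qq|>\epsilon's$ contributes to $\Xi''$, and the rest lies in $\Dc(K')$. In the latter we replace $\kappa_s$ by $\hat\kappa$, omit the shifts $\qq/s$, and extend the integration to all $\qq$. The total error is $O(s^{-\beta})$. By \eqref{one_hat} the result is $\sum_i\hat X^{0,\pp_i}(\vp)\,\Xi$, with $c_s$ in place of $c$. At most one line meets $\Oc_0$, so this is $\hat V\Xi$.
\end{proof}

\section{Adiabatic limit}\label{ad}

Let $S^m$ be the Fr\'echet space of smooth functions with $|\p^\ga f(x)|\leq C_\ga\br{x}^{m-|\ga|}$. Fix a ball $B_0$ about the origin, and a cone $\Cc=\{x^0>c|\xx|\}$ with $0<c<1$. We admit all $G$ with
\[
 g\in S^0\,,\qquad a\in S^{-1}\,,\qquad J\in S^{-3}\,,\qquad h\ \text{smooth and supported in}\ B_0\,.
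\]
In particular $g=e$ is admitted, and the functions $e\chi(x/T)$, $T\geq1$, form a bounded set for each $\chi\in C_c^\infty(M)$.

Fix a smooth real function $\vartheta(\tau)$, equal to $0$ for $\tau\leq1$ and to $1$ for $\tau\geq2$. The outgoing and the incoming currents of a configuration $p$ are
\[
 I_p^\pm(x)=\sum_i\sigma_ip_i\int\vartheta(\tau)\,\delta(x\mp\tau p_i)\,d\tau\,.
\]
For compactly supported data $\GG$ we consider operators $X(\GG)$ of two types, with classical counterparts $\hat X(\GG)$.
\begin{itemize}
\item[(I)] $\GG=G$, $X=S(G)$, and $\hat X=E_I(G)$ with $I=I^+_{p'}+I^-_p$.
\item[(II)] $\GG=(G_1,\dots,G_{2l})$ and $X=S(G_1)^{-1}S(G_2)\cdots S(G_{2l-1})^{-1}S(G_{2l})$. We require that $G_{2i-1}=G_{2i}$ in $\Cc\setminus B_0$, and $G_{2i}=G_{2i+1}$ outside $B_0$. To form $\hat X$ we replace $S$ by $E_I$, with $I=I^-_{p'}$ in the first factor, $I=I_p^-$ in the last, and $I=0$ in the others.
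\end{itemize}
Type (I) generates the scattering amplitudes, with time-ordered insertions of fields. Type (II) generates all products of interacting fields between incoming states. Let $\br{p'|X|p}$ be the kernel of $X$ between Fock states without photons; the numbers of fermions in $p'$ and $p$ may differ. We define
\begin{equation}\label{ad_M}
 e^{\Wc(\GG;p',p)}=\br{\W,\hat X(\GG)\W}\,,\qquad \Mc(\GG;p',p)=e^{-\Wc(\GG;p',p)}\br{p'|X(\GG)|p}\,.
\end{equation}
The exponent $\Wc$ is a polynomial of degree two in $\GG$, smooth on $U\times U$. For type (I) it is $W(gI+J)-iI(a)$.

\begin{thm}\label{ad_main}
Let $\beta<\frac12$, and let $F$ be a test function supported in a fixed compact subset of $U\times U$. In each order of perturbation theory, and uniformly for compactly supported $\GG,\GG'$ in any bounded set of admitted data, one has $|\Mc(\GG)(F)|\leq C\|F\|_{C^{N'}}$, and
\[
 |\Mc(\GG)(F)-\Mc(\GG')(F)|\leq CR^{-\beta}\|F\|_{C^{N'}}\qquad\text{if}\quad\GG=\GG'\ \text{for}\ |x|\leq R\,.
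\]
Consequently, for all admitted $\GG$, with no restriction on the support, the limit
\[
 \Mc(\GG)=\lim_{T\to\infty}\Mc\big(\chi(\cdot/T)\,\GG\big)
\]
exists in $\Dc'(U\times U)$ for each $\chi\in C_c^\infty(M)$ equal to $1$ near the origin. It does not depend on $\chi$, and it satisfies the same estimates.
\end{thm}

We make a remark on parameters, which will be used in the proof and later. Each coefficient of $\Mc$ is a polynomial in $\GG$, and the admitted data of a given type form a linear space. By polarization, a bound on such a polynomial which is uniform on bounded sets gives the same bound on the associated multilinear form. In particular it gives a Lipschitz bound. It also persists when $\GG$ depends smoothly on $(p',p)$: one expands $\GG$ in a Fourier series in these variables near $\supp F$, and absorbs the exponentials in $F$.

\begin{proof}
\emph{Step 1. Doubling the region.} Fix $\chi$, equal to $1$ for $|x|\leq1$ and to $0$ for $|x|\geq2$. Put $\GG_k=\chi(\cdot/2^k)\GG$ and $X_k=X(\GG_k)$. Decompose
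\[
 \chi(x/2)-\chi(x)=\zeta_+(x)+\zeta_-(x)\,,\qquad\supp\zeta_+\subset\Cc\,,\quad\supp\zeta_-\subset M\setminus\ov{V_+}\,,
\]
with both supports in $1\leq|x|\leq4$. The set $\Cc$ contains its causal future, and $M\setminus\ov{V_+}$ contains its causal past. So there are $\omega_+\in C_c^\infty(\Cc)$ and $\omega_-\in C_c^\infty(M\setminus\ov{V_+})$ such that $\omega_\pm=1$ near $(\supp\zeta_\pm+\ov{V_\pm})\cap\{|x|\leq4\}$. Abbreviate $[f]=S(f(\cdot/2^k)G)$ and $\chi_1=\chi+\zeta_-$. Two applications of \eqref{top_caus} give
\begin{gather*}
 [\chi+\zeta_-+\zeta_+]=V_k^+(G)\,[\chi]\,V_k^-(G)\,,\\
 V_k^+(G)=[\zeta_++\omega_+\chi_1]\,[\omega_+\chi_1]^{-1}\,,\qquad V_k^-(G)=[\omega_-\chi]^{-1}[\omega_-\chi+\zeta_-]\,.
\end{gather*}
For $k\geq k_0$, with $k_0$ large, the arguments of $V_k^\pm$ vanish in $B_0$. After rescaling by $s=2^k$ they lie in a bounded set of test functions supported away from the origin. So Theorem~\ref{sev_thm} applies to $V_k^\pm$.

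For type (II), our conditions on the $G_i$ make all factors $V_k^+$, and all inner factors $V_k^-$, cancel in pairs. Hence for both types
\begin{equation}\label{ad_rec}
 X_{k+1}=Y_kX_kZ_k\,,\qquad \hat X_{k+1}=\hat Y_k\hat X_k\hat Z_k\,.
\end{equation}
Here $Y_k=V_k^+(G)$, $Z_k=V_k^-(G)$ for type (I), and $Y_k=V_k^-(G_1)^{-1}$, $Z_k=V_k^-(G_{2l})$ for type (II). The second identity is derived in the same way as the first. On the supports of the arguments of $V_k^\pm$ the currents $I^\pm$ coincide with the full lines, and $I^\mp$ vanish. Therefore $\hat Y_k$ and $\hat Z_k$ are exactly the operators of Theorem~\ref{sev_thm}, for the configurations $p'$ and $p$ respectively.

\emph{Step 2. A logarithmic bound.} We claim that the coefficient of order $n$ satisfies
\begin{equation}\label{ad_log}
 |\br{\Xi_1,X_k^{(n)}\Xi_2}|\leq Ck^n\,\|\Xi_1\|_{N',2^k}\|\Xi_2\|_{N',2^k}\,,\qquad\Xi_i\in\Dc(K_i)\,,\quad k\geq k_0\,,
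\end{equation}
for all compact $K_i\subset U$ and all photon numbers. This is trivial for $n=0$, and for $k=k_0$ it follows from \eqref{top_temp}. By \eqref{ad_rec},
\[
 X_{k+1}^{(n)}-X_k^{(n)}=\sum_{n_1+n_2\geq1}Y_k^{(n_1)}X_k^{(n-n_1-n_2)}Z_k^{(n_2)}\,.
\]
Decompose $Y_k^{(n_1)*}\Xi_1$ and $Z_k^{(n_2)}\Xi_2$ by Theorem~\ref{sev_thm}. The terms containing a part $\Xi''$ are bounded uniformly in $k$, since \eqref{top_temp} bounds $X_k$ by a fixed power of $2^k$. The remaining terms are bounded by $Ck^{n-1}$ times the norms, by induction on $n$. The norms increase with $k$, so summation over $k$ gives \eqref{ad_log}.

Next, a coefficient of order $n$ of $\hat Z_i\cdots\hat Z_{m-1}$ is a sum of $O(m^n)$ products with at most $n$ nontrivial factors. The factors act in the order of decreasing scale. By \eqref{sev_est} and the monotonicity of the norms,
\begin{equation}\label{ad_cloud}
 \|\hat Z_i\cdots\hat Z_{m-1}(f\otimes\W)\|_{N,2^i}\leq Cm^n\|f\|_{C^{N'}}
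\end{equation}
for $f\in C_c^\infty(K)$, and likewise for the $\hat Y^*$. It follows from \eqref{ad_rec} that the coefficients of $e^{\pm\Wc(\GG_m)}$, with all their derivatives in the momenta, are $O(m^C)$ on compact sets. Expanding $Fe^{-\Wc}$ in tensor products, we obtain from \eqref{ad_log}
\begin{equation}\label{ad_apriori}
 |\Mc(\GG_k)(F)|\leq Ck^C\|F\|_{C^{N'}}\,.
\end{equation}

\emph{Step 3. The outer scales become classical.} Let $k_0\leq k<m$. For $k\leq i\leq m$ put
\[
 \Xi_{2,i}=\hat Z_i\cdots\hat Z_{m-1}(f\otimes\W)\,,\qquad\Xi_{1,i}=\hat Y_i^*\cdots\hat Y^*_{m-1}(f'\otimes\W)\,.
\]
By Theorem~\ref{sev_thm}, together with \eqref{top_temp} and \eqref{ad_rec}--\eqref{ad_cloud}, for any $\beta'<1$ we have
\[
 \br{\Xi_{1,i+1},X_{i+1}\Xi_{2,i+1}}-\br{\Xi_{1,i},X_i\,\Xi_{2,i}}=O(m^C2^{-\beta'i})\,.
\]
Sum this over $i$. It follows that, up to $O(m^C2^{-\beta'k})$, we may replace $X_m$ in $\Mc(\GG_m)(F)$ by $\hat YX_k\hat Z$, where $\hat Y=\hat Y_{m-1}\cdots\hat Y_k$ and $\hat Z=\hat Z_k\cdots\hat Z_{m-1}$.

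The operators $\hat Y_i$ and $\hat Z_i$ are multiples of $\no{e^{-iA(\ell_i')}}$ and $\no{e^{-iA(\ell_i)}}$, for certain currents $\ell_i'$, $\ell_i$ on the scale $2^i$. So $\hat Z\W$ and $\hat Y^*\W$ are eigenvectors of $A^-(x)$. For any normally ordered $X$ the expectation value in the photon vacuum is therefore
\begin{equation}\label{ad_coh}
 \br{\W,\hat YX\hat Z\W}=\br{\W,\hat Y\hat Z\W}\,\br{\W,X[\al_{k,m}]\W}\,,
\end{equation}
where
\[
 \al_{k,m}=\sum_{i=k}^{m-1}\al_i\,,\qquad\al_i(x)=i\int\big[D_+(x-y)\ell_i(y)+D_+(y-x)\ell_i'(y)\big]dy\,.
\]
After rescaling, the Fourier transforms of $\ell_i,\ell_i'$ decrease rapidly on the light cone, uniformly in $i$. Hence
\begin{equation}\label{ad_alpha}
 |\p_x^\ga\al_i(x)|\leq C_\ga2^{-i(1+|\ga|)}\,,
\end{equation}
and the same holds for the derivatives in $p',p$.

We apply \eqref{ad_coh} both to $X_k$ and to $\hat X_k$. In the second case the left side is $e^{\Wc(\GG_m)}$. In the quotient of the two identities the factor $\br{\W,\hat Y\hat Z\W}$ cancels, and so do the numerical factors from \eqref{top_shift}. Denote by $\GG^\al$ the data obtained by the substitution $a\to a+g\al$ in all components; they are again of type (I) or (II). We have shown that
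\begin{equation}\label{ad_red}
 \Mc(\GG_m)(F)=\Mc\big(\GG_k^{\al_{k,m}}\big)(F)+O(m^C2^{-\beta'k})\,.
\end{equation}

\emph{Step 4. Convergence.} On the right side of \eqref{ad_red} the field $\al_{k,m}$ may be multiplied by $\chi(\cdot/2^{k+1})$. By \eqref{ad_alpha} it is then bounded in $S^{-1}$, uniformly in $k$ and $m$. Moreover $\al_{k,m+1}-\al_{k,m}=\al_m$ is then $O(2^{k-m})$ in $S^{-1}$. Use \eqref{ad_red} for $m$ and for $m+1$, with the same $k$. The bound \eqref{ad_apriori} and the remark on parameters give
\[
 |\Mc(\GG_{m+1})(F)-\Mc(\GG_m)(F)|\leq Cm^C\big(2^{k-m}+2^{-\beta'k}\big)\|F\|_{C^{N'}}\,.
\]
For $k=\lfloor m/2\rfloor$ and $\beta'>2\beta$ this is $O(2^{-\beta m})$. If $\GG$ has compact support, then $\GG_m=\GG$ for large $m$. If $\GG=\GG'$ for $|x|\leq R$, then $\GG_m=\GG_m'$ for $2^{m+1}\leq R$. Summation over $m$ gives both estimates of the theorem, and its last statement follows from them.
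\end{proof}

\section{Exponentiation and undressing}\label{exp}

In the rest of the article $\chi\in C_c^\infty(M)$ is real and equal to $1$ near the origin, and $g_T=e\chi(\cdot/T)$. The order is now the power of $e$. We write $S_T=S(g_T,0,0,0)$, and denote by $\Wc_T$ the corresponding exponent. The indices $i,j$ run over all external particles, and $\eta_i$ is $+1$ for outgoing and $-1$ for incoming ones. Put $\cosh\theta_{ij}=p_i\cdot p_j$ and
\begin{equation}\label{exp_Gamma}
 \Gamma(p',p)=\frac{e^2}{8\pi^2}\Big[\sum_i1+\sum_{i\neq j}\eta_i\eta_j\sigma_i\sigma_j\big(\theta_{ij}-i\pi\delta_{\eta_i\eta_j}\big)\coth\theta_{ij}\Big]\,.
\end{equation}
The real part is the Bloch--Nordsieck exponent, and the imaginary part is the Coulomb phase.

\begin{thm}\label{exp_yfs}
In every order, in $\Dc'(U\times U)$,
\[
 \lim_{T\to\infty}T^{-\Gamma(p',p)}\br{p'|S_T|p}=e^{e^2c_\chi(p',p)}\,\Mc(p',p)\,,
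\]
where $c_\chi$ is a smooth function independent of $e$. The amplitude $\Mc=\Mc(e,0,0,0)$ does not depend on $\chi$, and it is Poincar\'e covariant.
\end{thm}
\begin{proof}
We show in the Appendix that $\Wc_T=\Gamma\log T+e^2c_\chi+o(1)$, with all derivatives in the momenta. So the limit follows from Theorem~\ref{ad_main}. The exponent $\Wc_T$ is invariant under a simultaneous Lorentz transformation of $\chi$, $p'$ and $p$. A translation of $g_T$ by a fixed vector $z$ is a translation of $\chi$ by $z/T$, and it changes $\Wc_T$ by $o(1)$. In both cases the transformed functions form a bounded set and equal $e$ on growing balls, so they lead to the same $\Mc$. The covariance of $\Mc$ now follows from that of $S$.
\end{proof}

We now show that the factor $T^\Gamma$ may be traded for a gauge factor. The passage to the radial gauge multiplies a charged field by the exponential of the integral of $A$ along the ray from the origin. This is the idea behind \cite{her22,her23}; see also \cite{man62,hs20} for related uses of line integrals. We insert these exponentials into the time-ordered product. To make this possible we first replace each ray by a smooth current with the same radiation.

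Let $\ell_i$ be the part of $g_T(I_{p'}^++I_p^-)$ which belongs to the particle $i$. Put $w_i(\tau)=\vartheta(\tau)\chi(\eta_i\tau p_i/T)$ and $r_i(x)=[(p_i\cdot x)^2-x^2]^{1/2}$. The function
\[
 \phi_i(x)=\frac{e\sigma_ip_i}{4\pi r_i(x)}\,w_i\big(\eta_ip_i\cdot x+r_i(x)\big)
\]
is the retarded potential of $\ell_i$ for an incoming particle, and the advanced potential for an outgoing one. We cut it off outside a narrow cone by means of
\[
 \Theta_i(x)=\vartheta(4\eta_ip_i\cdot x)\,\rho\big(r_i^2/(p_i\cdot x)^2\big)\,\tilde\chi(x/T)\,.
\]
Here $\rho$ and $\tilde\chi$ are real test functions, $\rho=1$ near $0$, and $\tilde\chi=1$ near $\supp\chi$. Fix a relatively compact open set $U_0\subset U$. We take $\supp\rho\subset(-1,1)$ so small that the $\Theta_i$ have disjoint supports for $p,p'\in U_0$. Define
\begin{equation}\label{exp_J}
 J_i=\Box(\Theta_i\phi_i)-\ell_i=[\Box,\Theta_i]\phi_i\,.
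\end{equation}
Then $A(J_i)=-A(\ell_i)$ for the free field, so that $e^{-iA(J_i)}$ is the gauge factor described above. Let $J^+_{p'}$ and $J^-_p$ be the sums of the $J_i$ over the outgoing and the incoming particles.

\begin{thm}\label{exp_undress}
The numbers $\vp_{i,T}=iW(\ell_i+J_i)$ are real, and each depends on one particle only. Let $\Phi_T^+(p')$ and $\Phi_T^-(p)$ be their sums over the outgoing and the incoming particles. In every order the limit
\[
 \lim_{T\to\infty}e^{i\Phi_T^+(p')+i\Phi_T^-(p)}\,\br{p'|S(g_T,0,J^+_{p'}+J^-_p,0)|p}
\]
exists in $\Dc'(U_0\times U_0)$, and does not depend on $\chi,\tilde\chi$. The same is true of
\[
 \lim_{T\to\infty}\br{p'|V_{p',T}^*\,O_T\,V_{p,T}|p}\,,\qquad V_{p,T}=e^{i\Phi_T^-(p)}S_T^{-1}S(g_T,0,J^-_p,0)\,,
\]
where $O_T$ is any product of the interacting fields $A$, $j$, $\psi$, $\bar\psi$ for the coupling $g_T$, smeared with fixed test functions of compact support.
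\end{thm}
\begin{proof}
The current $J_i$ is smooth, since $\Theta_i=1$ near $\supp\ell_i$. Where $\phi_i\neq0$ and $\Theta_i$ is not locally constant, one has $r_i\geq c\br{x}$. Hence $J_i$ is bounded in $S^{-3}$, uniformly for large $T$, together with its derivatives in $p_i$. For $|x|\leq cT$ it is independent of $T$, $\chi$ and $\tilde\chi$. By Theorem~\ref{ad_main} and the remark on parameters, the corresponding $\Mc$ has a limit independent of these functions.

It remains to find $\Wc$. The total current of a particle is $\Box B_i$, where $B_i=\Theta_i\phi_i$ has compact support. Hence $A(\Box B_i)=0$, and the operator \eqref{top_E} for this particle is the number $e^{W(\Box B_i)}$. By unitarity it is a phase. For $i\neq j$ we have $(\Box B_i,\Box B_j)_F=-i\int B_i\cdot\Box B_j\,dx=0$. So $\Wc=-i\Phi_T^+(p')-i\Phi_T^-(p)$, which proves the first statement.

Apart from the phases, $V_{p',T}^*O_TV_{p,T}$ is generated by an operator of type (II), because $J^-_p$ is supported in $V_-$. In $\hat X$ the first and the last factors are the numbers $e^{i\Phi_T^-(p')}$ and $e^{-i\Phi_T^-(p)}$, and the other factors do not depend on $T$. This proves the second statement.
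\end{proof}

\section{Asymptotics of the current and the field}\label{space}

We return to the Fock states, and consider the scaling limits which were studied in the first order in \cite[Section 8]{her23}. Let $J_0$ be a smooth real current supported in $V_-$. We assume that outside a bounded set it equals a current $J_\infty$, homogeneous of degree $-3$. It supplies a radiation field with an infrared tail, in the manner of the test currents of \cite{her98}, and it may be zero. Put $G_T=(g_T,0,\chi(\cdot/T)J_0,0)$. Let $\Wc_T^0(p',p)$ be the exponent of type (II) for the pair $(G_T,G_T)$; it vanishes for $p'=p$.

For a configuration $p$, let $I_p$ be the sum of the full lines $\mR p_i$ with weights $\sigma_i$, and let
\[
 C_p(x)=\sum_i\frac{e\sigma_ip_i}{4\pi r_i(x)}
\]
be the Coulomb potential of the particles. We denote by $\delta(p',p)$ the kernel of the unit operator.

\begin{thm}\label{space_lim}
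Let $G=(0,a,J,0)$ have compact support outside $\ov{V_+}$, and let $G^R$ be scaled as in \eqref{top_scale}. In every order, in $\Dc'(U\times U)$,
\begin{multline*}
 \lim_{R\to\infty}\lim_{T\to\infty}e^{-\Wc^0_T(p',p)}\br{p'|S(G_T)^{-1}S(G_T+G^R)|p}\\
 =\delta(p',p)\exp\big[W(J)-iJ(C_p+D^\ret*J_\infty)-iI_p(a)\big]\,.
\end{multline*}
In particular, in this sense the interacting current tends to $I_p$, and the interacting potential tends to $C_p+D^\ret*J_\infty$.
\end{thm}
\begin{proof}
Choose the cone $\Cc$ disjoint from $\supp G$. The pairs $(G_T,G_T+G^R)$ form a bounded set of data of type (II), and they coincide with $(G_T,G_T)$ for $|x|\leq cR$. For the latter pair $X=1$. Hence, by Theorem~\ref{ad_main}, their $\Mc$ has a limit for $T\to\infty$, which equals $\delta(p',p)+O(R^{-\beta})$.

This has to be multiplied by the exponential of
\[
 \Wc-\Wc_T^0=W(J)+(J^R,\ell_p)_F-(\ell_{p'},J^R)_+-iI^-_p(a^R)\,,\qquad\ell_p=\chi(\cdot/T)(eI_p^-+J_0)\,.
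\]
Split $\ell_p$ and $\ell_{p'}$ into dyadic pieces. A piece on the scale $\la$ has total variation $O(\la)$, and the potentials of $J^R$ are $O(1/R)$. So for $\la\leq CR$ it contributes $O(\la/R)$. For $\la>CR$, with $C$ large, it is earlier than $\supp J^R$. Then $D_F$ may be replaced by $D_+$, and the bound \eqref{ad_alpha} gives $O(R/\la)$. The same estimates hold for the derivatives in the momenta. Thus $\Wc-\Wc_T^0$ converges for $T\to\infty$, and it is bounded uniformly in $R$ with all derivatives.

So only the term with $\delta(p',p)$ survives for $R\to\infty$. On its support the two middle terms combine to $-iJ^R(D^\ret*\ell_p)$. By rescaling and the above bounds this tends to $-iJ(C_p+D^\ret*J_\infty)$, since outside $\ov{V_+}$ the retarded potential of the incoming rays is $C_p$. Finally, $I_p^-(a^R)=I_p(a)$ for large $R$.
\end{proof}

Our last result connects the past with the future. It concerns real photons with wavelengths of the order of $T$. Their amplitudes are generated by $S_T[\al^T]$, where $\al$ is a smooth solution of the wave equation and $\al^T(x)=T^{-1}\al(x/T)$. Let $I^0$ be the current $I^+_{p'}+I^-_p$ with $\vartheta$ replaced by the Heaviside function.

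\begin{thm}\label{space_soft}
In every order, in $\Dc'(U\times U)$:
\begin{itemize}
\item[(i)] (Soft photon theorem.)
\[
 \lim_{T\to\infty}e^{-\Wc_T}\br{p'|S_T[\al^T]|p}=e^{-ieI^0(\chi\al)}\,\Mc(p',p)\,.
\]
\item[(ii)] (Matching property.) Let $J$ have compact support in $x^2<0$, and let $C(J)$ be the operator of multiplication by $J(C_p)$. On any open set of configurations for which $\chi=1$ on $\supp I^0\cap\supp(D*J)$,
\[
 \lim_{T\to\infty}e^{-\Wc_T}\br{p'|\,[A(J^T)+C(J),S_T]\,|p}=0\,,\qquad J^T(x)=T^{-3}J(x/T)\,.
\]
\end{itemize}
\end{thm}
\noindent
For bounded momenta the condition in (ii) holds whenever $\chi=1$ on a large enough ball.
\begin{proof}
(i) By \eqref{top_shift} we have $S_T[\al^T]=S(g_T,g_T\al^T,0,0)$. The potential $g_T\al^T$ is bounded in $S^{-1}$. For $|x|\leq\sqrt T$ it coincides with a potential which is $O(T^{-1/2})$ in $S^{-1}$. By Theorem~\ref{ad_main} and the Lipschitz bound, $\Mc(g_T,g_T\al^T,0,0)\to\Mc$. The exponent differs from $\Wc_T$ by $-i(I^+_{p'}+I^-_p)(g_T\al^T)$, which tends to $-ieI^0(\chi\al)$ with all derivatives.

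(ii) The commutator $[A(J^T),S_T]$ is the term of $S_T[\al^T]$ linear in $\al=-iD*J$. By (i) it contributes $eJ(D*I^0)\Mc$ to the limit. In the spacelike region $eD^\ret*I^0=C_p$ and $eD^\adv*I^0=C_{p'}$. So the contribution is $J(C_p-C_{p'})\Mc$, and it cancels that of $[C(J),S_T]$.
\end{proof}

\section{Conclusions and discussion}\label{diss}

We have shown that the adiabatic limit of renormalized QED between states of charged particles is governed, in all orders, by a classical current. The exponentiation of \cite{yfs61,wei65} thus becomes a theorem for M\o ller and Bhabha scattering, for processes with any number of pairs, and for form factors of products of fields. Vacuum polarization and light-by-light scattering are included. Their only effect on the exponent is that $e$ is the physical charge. The momenta need only be distinct within the incoming and within the outgoing configuration, so the forward direction and the thresholds of intermediate states are covered.

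Theorems~\ref{space_lim} and \ref{space_soft} confirm, for matrix elements, the expectations of \cite{her23} on the long-range structure. The asymptotic current is that of free particles. The spacelike tail of the field is the sum of their Coulomb fields and of the tail of the radiation, with no corrections. The corresponding sum of operators commutes with scattering in the limit. This is the quantum form of the matching property of \cite{her95}, known also as the Ward identity of large gauge transformations \cite{cl15}. Theorem~\ref{exp_undress} shows that the mechanism proposed in \cite{her23} survives renormalization: radial gauge factors cancel the divergent soft factor and the mutual Coulomb phases.

Three limitations should be stated. First, real photons of fixed nonzero energy are not admitted in the external states. Our norms require the photons to be soft on each scale, and a hard photon would call for a separate analysis of collinear momenta. For this reason the conjecture of \cite{duc21}, whose states and clouds contain such photons, is not settled in full. Second, we prove convergence of matrix elements in the Feynman gauge. We do not prove convergence of operators, or positivity of the limit. Third, our gauge factors stand inside the time-ordered product, while in \cite{her23} the gauge is built into the free incoming potential. The strong asymptotic limit of the Dirac field conjectured there is not established here.

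\setcounter{subsection}{0}
\renewcommand{\thesubsection}{\Alph{subsection}}

\section*{Appendix}

\subsection{The exponent $\Gamma$}

In the notation of Section~\ref{exp} we have $\Wc_T=\frac12\sum_{i,j}(\ell_i,\ell_j)_F$. The substitution $\tau=e^\la$, $\tau'=e^{\la+\xi}$ gives
\[
 (\ell_i,\ell_j)_F=-\frac{e^2\sigma_i\sigma_j}{4\pi^2}\cosh\theta_{ij}\int k_{ij}(\xi)\,n_{ij}(\xi)\,d\xi\,,\qquad
 n_{ij}(\xi)=\int w_i(e^\la)w_j(e^{\la+\xi})\,d\la\,.
\]
For $i\neq j$ the kernel is $k_{ij}=(2\cosh\xi-2\eta_i\eta_j\cosh\theta_{ij}-i0)^{-1}$. The kernel $k_{ii}$ is the mean of $[2\sinh\frac12(\xi\pm i0)]^{-2}$.

For $|\xi|\leq\log T-C$ the inner and the outer cutoffs in $n_{ij}$ do not overlap. There $n_{ij}-\log T$ is a smooth function independent of $T$. For all $\xi$ this difference and its derivatives are $O(\br{\xi})$, while $k_{ij}=O(e^{-|\xi|})$ at infinity. Hence
\[
 \int k_{ij}n_{ij}\,d\xi=\log T\int k_{ij}\,d\xi+c_{ij}+O(T^{-1}\log T)\,,
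\]
with all derivatives in the momenta. The term $c_{ij}$ is smooth in the momenta. Under small translations of $\chi$ it varies continuously, and the error is uniform. Finally,
\[
 \int k_{ij}\,d\xi=\begin{cases}
 \theta_{ij}/\sinh\theta_{ij}\,,&\eta_i\neq\eta_j\,,\\
 (i\pi-\theta_{ij})/\sinh\theta_{ij}\,,&\eta_i=\eta_j\,,\ i\neq j\,,\\
 -1\,,&i=j\,.
 \end{cases}
\]
The first integral is elementary, and the second is its analytic continuation. The third follows from the primitive $-\frac12\coth\frac12\xi$. This gives \eqref{exp_Gamma}.

\begin{thebibliography}{99}
\small
\bibitem{bs75} P. Blanchard, R. S\'en\'eor, Green's functions for theories with massless particles (in perturbation theory), Ann. Inst. H. Poincar\'e A 23 (1975) 147.
\bibitem{bn37} F. Bloch, A. Nordsieck, Note on the radiation field of the electron, Phys. Rev. 52 (1937) 54.
\bibitem{bf00} R. Brunetti, K. Fredenhagen, Microlocal analysis and interacting quantum field theories: renormalization on physical backgrounds, Commun. Math. Phys. 208 (2000) 623.
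\bibitem{buch86} D. Buchholz, Gauss' law and the infraparticle problem, Phys. Lett. B 174 (1986) 331.
\bibitem{cl15} M. Campiglia, A. Laddha, Asymptotic symmetries of QED and Weinberg's soft photon theorem, JHEP 07 (2015) 115.
\bibitem{dol64} J. D. Dollard, Asymptotic convergence and the Coulomb interaction, J. Math. Phys. 5 (1964) 729.
\bibitem{duc18} P. Duch, Weak adiabatic limit in quantum field theories with massless particles, Ann. Henri Poincar\'e 19 (2018) 875.
\bibitem{duc21} P. Duch, Infrared problem in perturbative quantum field theory, Rev. Math. Phys. 33 (2021) 2150032, arXiv:1906.00940.
\bibitem{df99} M. D\"utsch, K. Fredenhagen, A local (perturbative) construction of observables in gauge theories: the example of QED, Commun. Math. Phys. 203 (1999) 71, arXiv:hep-th/9807078.
\bibitem{eg73} H. Epstein, V. Glaser, The role of locality in perturbation theory, Ann. Inst. H. Poincar\'e A 19 (1973) 211.
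\bibitem{eg76} H. Epstein, V. Glaser, Adiabatic limit in perturbation theory, in: G. Velo, A. S. Wightman (eds.), \emph{Renormalization Theory}, Reidel, 1976.
\bibitem{fs26} I. Frolov, A. Schwarz, Infrared problem in quantum electrodynamics, arXiv:2608.00204.
\bibitem{gy73} G. Grammer, D. R. Yennie, Improved treatment for the infrared-divergence problem in quantum electrodynamics, Phys. Rev. D 8 (1973) 4332.
\bibitem{hs20} H. Hannesdottir, M. D. Schwartz, $S$-matrix for massless particles, Phys. Rev. D 101 (2020) 105001.
\bibitem{her95} A. Herdegen, Long-range effects in asymptotic fields and angular momentum of classical field electrodynamics, J. Math. Phys. 36 (1995) 4044.
\bibitem{her98} A. Herdegen, Semidirect product of CCR and CAR algebras and asymptotic states in quantum electrodynamics, J. Math. Phys. 39 (1998) 1788.
\bibitem{her22} A. Herdegen, Almost radial gauge, Ann. Henri Poincar\'e 23 (2022) 931.
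\bibitem{her23} A. Herdegen, Undressing the electron, arXiv preprint, October 2023.
\bibitem{kf70} P. P. Kulish, L. D. Faddeev, Asymptotic conditions and infrared divergences in quantum electrodynamics, Theor. Math. Phys. 4 (1970) 745.
\bibitem{man62} S. Mandelstam, Quantum electrodynamics without potentials, Ann. Phys. 19 (1962) 1.
\bibitem{sch95} G. Scharf, \emph{Finite Quantum Electrodynamics: The Causal Approach}, 2nd ed., Springer, 1995.
\bibitem{sta00} O. Steinmann, \emph{Perturbative Quantum Electrodynamics and Axiomatic Field Theory}, Springer, 2000.
\bibitem{wei65} S. Weinberg, Infrared photons and gravitons, Phys. Rev. 140 (1965) B516.
\bibitem{yfs61} D. R. Yennie, S. C. Frautschi, H. Suura, The infrared divergence phenomena and high-energy processes, Ann. Phys. 13 (1961) 379.
\end{thebibliography}

\end{document}
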